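\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\RP{\mathbb{R}P}
\def\CA{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\CS{\mathcal{S}}
\def\fs{\mathfrak{s}}
\def\dbar{\bar\partial}
\def\Diff{\mathrm{Diff}}
\def\Symp{\mathrm{Symp}}
\def\pr{\mathrm{pr}}

\begin{document}

\title[Cohomotopy and symplectic forms]{Stable cohomotopy and spaces of\\ symplectic forms on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monopole map, twisted by an exotic involution, obstructs families of symplectic forms parametrized by real projective spaces. As a consequence, the space of cohomologous symplectic forms on a four-manifold with $b_1=0$ and $b_+\equiv 3 \bmod 4$ has non-zero homotopy groups in infinitely many degrees, provided one of the forms is reversed by an involution with fixed points. This applies to every integral class of positive square on the $K3$ surface.
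\end{abstract}
\maketitle

\section{Introduction}

\noindent
In 1965, J\"urgen Moser \cite{Moser} showed that a path of cohomologous symplectic forms on a closed manifold $X$ comes from an isotopy. The space $\CS_a$ of symplectic forms in a class $a$ thus measures the difference between diffeomorphisms and symplectomorphisms. To determine its topology in dimension four is an old problem, surveyed in \cite{Salamon}. Donaldson \cite{Donaldson} proposed to attack it with a geometric flow, the hyperk\"ahler manifolds being the test case.

For $\R^4$ and $\C P^2$, Gromov's work \cite{Gromov} turns the problem into one about diffeomorphism groups. Watanabe's classes \cite{Watanabe}, for instance, give rational homotopy classes of forms on $\R^4$ which are standard at infinity. For $b_+>1$ no such translation is available, and the results of which I am aware concern single degrees. Kronheimer \cite{Kronheimer} found non-trivial spheres of dimension $b_+-2$ on suitable algebraic surfaces. Smirnov \cite{Smirnov} found infinitely many independent loops on the $K3$ surface, for special classes $a$. On the four-torus, $\CS_a$ was recently shown to be disconnected \cite{Torus}. This left open whether the homotopy of $\CS_a$ stops in some degree, even for the $K3$ surface.

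The loops and spheres just mentioned are detected by counting monopoles. We will instead follow Bauer and Furuta \cite{BF} and use the stable cohomotopy class of the monopole map. This class sees arbitrarily far into a parameter space, and the outcome is the following.

\begin{thm}\label{main}
Let $(X,\omega)$ be a closed connected symplectic four-manifold with $b_1=0$ and $b_+\equiv 3\bmod 4$, and let $a=[\omega]$. Suppose that $\iota^*\omega=-\omega$ for some smooth involution $\iota$ which has a fixed point. Then for every $m\geq 1$ there is an integer $k$ with
\[ m\leq k\leq 2m+5\qquad\text{and}\qquad \pi_k(\CS_a,\omega)\neq 0. \]
The same holds for the space of all symplectic forms on $X$.
\end{thm}

Here spaces of forms carry the $C^\infty$-topology. The hypotheses are met by the Fubini--Study form on any smooth complete intersection surface of odd geometric genus. On the $K3$ surface, every integral class of positive square contains a form which meets them. So the component of such a form is not aspherical, and no flow can contract it.

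The theorem has its limits. It does not locate $k$ precisely, and it says nothing for $b_+\equiv 1\bmod 4$. Nor does it decide whether $\CS_a$ is connected for the $K3$ surface.

The mechanism shows up already in finite dimensions. The Hopf map
\[ \C^2\to\R\oplus\C,\qquad (\alpha,\beta)\mapsto(|\alpha|^2-|\beta|^2,\,2\alpha\bar\beta) \]
commutes with complex conjugation. The preimage of a non-zero real point is a circle, and on real parts the map has degree two. This is how the monopole map of a symplectic manifold looks, by a theorem of Taubes. Now smash the Hopf map with an equivariant self-map of a sphere which has degree $1$, but degree $9$ on the fixed set. Forgetting the involution, nothing has changed. However, twist the new map over $\RP^8$, using the involution as monodromy. Then $K$-theory shows that this family cannot be deformed to one in which the preimage of a point is a single regular circle in each fiber.

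We will produce such a change by altering $\iota$ inside a ball. The alteration can be made invisible over any given $\RP^m$, so that a twisted family of symplectic forms exists there. Over $\RP^{2m+6}$ the monopole map forbids such a family. Somewhere in between, a homotopy group must be in the way.

The closest earlier work is that of Kang, Park and Taniguchi \cite{KPT}. They construct an exotic involution of $S^4$, and among other things they prove that the space of positive scalar curvature metrics on $S^4$ has non-zero homotopy groups in infinitely many degrees. That result is the model for \ref{main}, and we use their involution. The degree invariant which detects it is due to Miyazawa \cite{Miyazawa}; we need Baraglia's product formula \cite{Baraglia} for it. The use of Taubes' theorem to obstruct families of symplectic forms goes back to \cite{Kronheimer}. The $K$-theory degree is classical, compare \cite{tD} and \cite{BF}.

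\section{Fredholm maps over projective spaces}

\noindent
Let $H'$ and $H$ be separable real Hilbert spaces with orthogonal $\Z_2$-actions, all eigenspaces being infinite dimensional. The sphere $S^M$, with $M\geq 2$, carries the antipodal action. A {\it Fredholm map over} $S^M$ will be a continuous equivariant map
\[ f=l+c:S^M\times H'\to H, \]
where $l$ is a norm continuous family of linear Fredholm operators and $c$ is compact. We always require that preimages of bounded sets be bounded. A homotopy is such a map over $S^M\times[0,1]$.

By \cite[2.2, 2.6]{BF}, such a map is proper and defines an equivariant stable cohomotopy class, twisted by the index bundle of $l$. A representative is obtained as follows. Take a disc $D'\subset H'$ so large that the preimage of the closed unit disc lies in the interior of $S^M\times D'$. For a large finite dimensional invariant subspace $V\subset H$, the preimage $V'=l^{-1}(V)$ is an equivariant vector bundle over $S^M$. The class of $f$ is represented by
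\[ f_V=l+\pr_V\circ c:\ (V'\cap D',\,V'\cap\partial D')\to (V,\,V\setminus\{0\}). \]

Suppose that the index bundle, viewed over $\RP^M$, has rank zero and admits a $spin^c$-structure. Choose $V$ to be a complex representation. Then $V$ and $V'$ have Thom classes in equivariant $K$-theory, and the equation
\[ f_V^*(U_V)=\delta(f)\cdot U_{V'} \]
defines an element $\delta(f)$ of $K_{\Z_2}(S^M)=K(\RP^M)$. Two $spin^c$ Thom classes of the same bundle differ by a factor $\pm L$, with $L$ a complex line bundle. Let's call such a factor a {\it trivial unit}. Up to a trivial unit, $\delta(f)$ depends only on the homotopy class of $f$.

Write $\xi$ for the complex sign representation and for the associated line bundle over $\RP^M$. The trivial units are $\pm1$ and $\pm\xi$. By \cite[7.3]{Adams}, the element $1-\xi\in K(\RP^M)$ has additive order $2^{\lfloor M/2\rfloor}$.

Call $f$ {\it regular with $p$ zeros} if the following hold:
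\begin{enumerate}
\item The map $c$ has a continuous fiberwise derivative $c'$. The operators $c'(x)$, for $x$ in any bounded set, map the unit ball into one compact set.
\item The zero set of $f$ is a disjoint union of $p$ continuous equivariant sections, along which $l+c'$ is invertible.
\end{enumerate}

\begin{lem}\label{local}
If $f$ is regular with $p$ zeros, then $\delta(f)$ is a sum of $p$ trivial units.
\end{lem}

\begin{proof}
As $V$ grows, $(1-\pr_V)c$ and its derivative tend to zero uniformly on $S^M\times D'$. Since $f$ is proper, its norm is bounded from below outside any tubular neighbourhood of the $p$ sections. By the inverse function theorem, for large $V$ the zeros of $l+\pr_V\circ c$ in $S^M\times D'$ form $p$ equivariant sections, along which the derivative is invertible. These zeros lie in $V'$, because $l(x)=-\pr_Vc(x)$ belongs to $V$. The derivative maps $V'$ injectively to $V$, and hence isomorphically, as the ranks agree.

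By excision, $f_V^*(U_V)$ is a sum of contributions from the sections. Near each of them, $f_V$ is homotopic to its derivative. The pullback of $U_V$ under a bundle isomorphism is a Thom class of $V'$, so each section contributes a trivial unit.
\end{proof}

Now let $f_0=l+c:H'\to H$ be a single equivariant Fredholm map, with bounded preimages of bounded sets. Suppose that the kernel and cokernel of $l$ are isomorphic representations. Then $f_0$ is represented by an equivariant self-map of a sphere $V^+$. The degrees $\deg f_0$ and $\deg f_0^{\Z_2}$ of this map and of its restriction to the fixed set are defined up to sign. We may also view $f_0$ as a constant family over $S^M$.

\begin{prop}\label{congruence}
Suppose $\deg f_0=0$. If the constant family $f_0$ over $S^M$ is homotopic to a regular map with two zeros, then
\[ \tfrac12\deg f_0^{\Z_2}\equiv 0\ \text{ or }\ \pm1 \pmod{2^{\lfloor M/2\rfloor}}. \]
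\end{prop}

\begin{proof}
The self-map of $V^+$ multiplies $U_V$ by an element $x+y\xi$ of the representation ring. Forgetting the action gives $x+y=\deg f_0=0$. On the fixed sphere, $U_V$ restricts to the Bott class times a power of $1-\xi$. The character of this factor does not vanish at the generator of $\Z_2$, so $x-y=\deg f_0^{\Z_2}$. Hence
\[ \delta(f_0)=\pm\tfrac12\deg f_0^{\Z_2}\cdot(1-\xi). \]
By \ref{local}, this element of rank zero is a sum of two trivial units. It is therefore $0$ or $\pm(1-\xi)$.
\end{proof}

\section{Involutions on four-space}

\noindent
Let $\rho$ be the involution $(x,z)\mapsto(x,-z)$ of $\R^2\times\C$, and let $G$ be the group of compactly supported diffeomorphisms of this space. Families in $G$ are understood to have a common compact support. Conjugation by $\rho$, or by a translation, acts trivially on the homotopy groups of $G$, since these maps are connected to the identity through isometries.

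We consider smooth involutions $T$ which agree with $\rho$ outside a compact set. Such an involution extends to $S^4$. Call $T$ {\it standard over} $S^k$ if there is a continuous map $g:S^k\to G$ with
\begin{equation}\label{standard}
g(-b)=T\circ g(b)\circ\rho\qquad\text{for all }b\in S^k.
\end{equation}
This says that the bundles over $\RP^k$ with monodromies $T$ and $\rho$ are isomorphic relative to infinity. Every $T$ is standard over $S^0$.

Let $B$ be a ball about the origin which contains the support of $T\rho$. Let $t$ be a translation along $\R^2\times\{0\}$ which moves $B$ off itself. The involution which equals $T$ on $B$, equals $tTt^{-1}$ on $tB$ and equals $\rho$ elsewhere will be called a {\it double} of $T$. On $S^4$ it is an equivariant connected sum of two copies of $T$.

\begin{lem}\label{double}
If $T$ is standard over $S^k$, then some double of $T$ is standard over $S^{k+1}$.
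\end{lem}

\begin{proof}
Fix a base point $b_0\in S^k$, on the equator if $k>0$. For a map $g:S^k\to G$, let $[g]\in\pi_k(G)$ be the class of $b\mapsto g(b_0)^{-1}g(b)$. Additive notation will be used also for $k=0$, where only the powers of a single element occur.

Let $g$ satisfy \eqref{standard}. We first find a map $g_1$ which also satisfies \eqref{standard} and has $[g_1]=-[g]$.

Suppose $k$ is even. From \eqref{standard} one gets
\[ g(-b_0)^{-1}g(-b)=\rho\,g(b_0)^{-1}g(b)\,\rho. \]
The left side represents $(-1)^{k+1}[g]=-[g]$ and the right side represents $[g]$. So $g_1=g$ will do.

Suppose $k$ is odd. Represent $-[g]$ by a map $u$ on the upper hemisphere which sends the equator to the identity. Extend it to $S^k$ by $u(-b)=\rho\,u(b)\,\rho$. The antipodal map has degree one, so the extended map has $[u]=-2[g]$. The pointwise product $g_1=gu$ satisfies \eqref{standard}, and $[g_1]=-[g]$.

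Now choose $B$ to contain all the supports, and form the corresponding double. The map
\[ g_2(b)=t\,g_1(b)\,t^{-1}\circ g(b) \]
satisfies \eqref{standard} for the double, as one checks separately on $B$ and on $tB$. Its two factors have disjoint supports, so $[g_2]=[g_1]+[g]=0$. Thus $g_2$ extends over the upper hemisphere of $S^{k+1}$. Formula \eqref{standard} then defines it on the lower one.
\end{proof}

\begin{cor}\label{tower}
Let $\sigma$ be a smooth involution of the oriented standard four-sphere whose fixed set is a two-sphere. For each $m$ there is an involution $T_m$ which is standard over $S^m$ and whose extension to $S^4$ is an equivariant connected sum of $2^m$ copies of $\sigma$.
\end{cor}

\begin{proof}
Near a fixed point, $\sigma$ is linear in a suitable chart. By the disc theorem, an orientation preserving diffeomorphism of $S^4$ moves this chart to the standard one at infinity. So $\sigma$ is conjugate to the extension of an involution $T_0$ as above. Apply \ref{double} $m$ times.
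\end{proof}

\section{The monopole map}

\noindent
Let $X$ be a closed connected oriented four-manifold with $b_1=0$. Let $\tau$ be an involution of $X$ whose fixed set is a non-empty surface. A {\it real $spin^c$-structure} is a $spin^c$-structure $\fs$ together with an antilinear involutive lift $\tilde\tau$ of $\tau$ to the spinor bundles $S^\pm$, compatible with Clifford multiplication. The group $\Z_2$ acts by $\tilde\tau$ on spinors and by $-\tau^*$ on imaginary forms.

Fix an invariant connection $A$ on the determinant line. For a metric $g$ and an imaginary self-dual form $\eta$, the monopole map is
\begin{align*}
\mu_{g,\eta}:\CA=\Gamma(S^+)\oplus i\Omega^1&\longrightarrow \CC=\Gamma(S^-)\oplus i\Omega^+\oplus i\Omega^0/i\R,\\
(\phi,\theta)&\longmapsto\big(D_{A+2\theta}\phi,\ F^+_{A+2\theta}-q(\phi)-\eta,\ d^*\theta\big).
\end{align*}
Here $q$ is the usual quadratic map. Source and target are completed in $L^2_s$ and $L^2_{s-1}$ for some $s>4$. The bundles for different metrics are identified with those for a fixed invariant metric $g_0$, by means of the positive endomorphism relating the metrics. The involution then intertwines $\mu_{g,\eta}$ with $\mu_{\tau^*g,-\tau^*\eta}$.

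The nonlinear part of $\mu_{g,\eta}$ is a continuous quadratic map into $L^2_s$, followed by the compact inclusion into $L^2_{s-1}$. So it satisfies condition (1) in the definition of regularity. Preimages of bounded sets are bounded by \cite[3.1]{BF}, and the estimate is uniform over compact families of pairs $(g,\eta)$, compare \cite{BK}.

Let $d$ be the complex index of the Dirac operator. Write $b_+^{\tau}$ and $b_+^{-\tau}$ for the dimensions of the $+1$ and $-1$ eigenspaces of $\tau^*$ on self-dual harmonic forms. The equivariant map $\mu_0=\mu_{g_0,0}$ restricts to the fixed subspaces as a Fredholm map of index $d-b_+^{-\tau}$. If this index vanishes, the absolute value of the degree of the restriction is Miyazawa's invariant, denoted $\deg(X,\tau,\fs)$. Two facts about it will be quoted.

\begin{thm}\label{quoted}
\leavevmode
\begin{enumerate}
\item {\rm (Baraglia \cite[\S1.2, part 7]{Baraglia}; for knotted spheres, Miyazawa \cite{Miyazawa})} Real $spin^c$-structures can be glued under equivariant connected sum at fixed points, and the degree is multiplicative under this operation.
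\item {\rm (Kang--Park--Taniguchi \cite[\S\S4--5]{KPT})} There is a smooth involution $\sigma$ of the standard four-sphere, with fixed set a two-sphere, whose real $spin^c$-structure has degree $3$.
\end{enumerate}
\end{thm}

Next comes the theorem of Taubes \cite{Taubes}. We repeat its proof in order to see that the threshold is uniform in families.

Let $\omega$ be a symplectic form with compatible almost complex structure $J$ and metric $g$. The canonical $spin^c$-structure has $S^+=\Lambda^{0,0}\oplus\Lambda^{0,2}$ and Dirac index $d=(b_++1)/2$. Its determinant line has a canonical connection $A_\omega$, whose Dirac operator is $\sqrt2(\dbar+\dbar^*)$. Write other connections as $A_\omega+2\theta$. Taubes' perturbation $\eta_r(\omega,g)$ is $F^+_{A_\omega}$ plus a fixed multiple of $ir\omega$. After rescaling the spinor $\phi=(\alpha,\beta)$, the perturbed equations read
\begin{equation}\label{SW}
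\dbar_\theta\alpha+\dbar_\theta^*\beta=0,\qquad (d\theta)^{0,2}=\bar\alpha\beta,\qquad i\Lambda d\theta=r+|\beta|^2-|\alpha|^2.
\end{equation}
Replacing $\omega$ by $-\omega$ dualizes the determinant line and its connection, so $\eta_r(-\omega,g)=-\eta_r(\omega,g)$. Let $N:\Lambda^{1,0}\to\Lambda^{0,2}$ be the bundle map $\psi\mapsto-(d\psi)^{0,2}$, and put $C=\sup|N|$.

\begin{lem}\label{Taubes}
For $r>C^2$, the zero set of $\mu_{g,\eta_r}$ for the canonical $spin^c$-structure is a single free orbit of the circle of constant gauge transformations. Along it the derivative is surjective, with kernel tangent to the orbit.
\end{lem}

\begin{proof}
Since $\omega$ is closed, Stokes' theorem gives
\begin{equation}\label{Stokes}
\|\partial_\theta\alpha\|^2-\|\dbar_\theta\alpha\|^2=\int_X i\Lambda d\theta\,|\alpha|^2\qquad\text{and}\qquad\int_X i\Lambda d\theta=0.
\end{equation}
Furthermore $\dbar_\theta\dbar_\theta\alpha=(d\theta)^{0,2}\alpha+N\partial_\theta\alpha$. For a solution of \eqref{SW} one therefore has
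\[ \|\dbar_\theta\alpha\|^2=-\langle\dbar_\theta\dbar_\theta\alpha,\beta\rangle=-\int_X|\alpha|^2|\beta|^2-\langle N\partial_\theta\alpha,\beta\rangle. \]
Combining this with \eqref{Stokes} and the third equation in \eqref{SW} leads to
\[ \|\nabla_\theta\alpha\|^2+\int_X\Big((r-|\alpha|^2)^2+r|\beta|^2+|\alpha|^2|\beta|^2\Big)\ \leq\ 2C\,\|\nabla_\theta\alpha\|\,\|\beta\|. \]
For $r>C^2$ all terms vanish. So the solution is gauge equivalent to $(\alpha,\beta,\theta)=(\sqrt r,0,0)$. As $b_1=0$, its gauge orbit meets the Coulomb slice in one circle.

Let $(u,\dot\beta,\dot\theta)$ solve the linearization of \eqref{SW} at this point. After an infinitesimal gauge transformation, $u$ is real. With $\psi=du+\sqrt r\,\dot\theta$, the linearized equations are
\[ \psi^{0,1}+\dbar^*\dot\beta=0,\qquad (d\dot\theta)^{0,2}=\sqrt r\,\dot\beta,\qquad i\Lambda d\dot\theta=-2\sqrt r\,u. \]
The second order part of \eqref{Stokes} gives $\|\psi^{1,0}\|^2-\|\psi^{0,1}\|^2=-4r\|u\|^2$. Also $\dbar\psi^{0,1}=r\dot\beta+N\psi^{1,0}$. The same computation as before yields
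\[ \|\psi\|^2+4r\|u\|^2+2r\|\dot\beta\|^2\leq 2C\,\|\psi\|\,\|\dot\beta\|, \]
so $u$, $\dot\beta$ and $\dot\theta$ vanish. Thus the kernel of the derivative of $\mu_{g,\eta_r}$ is the tangent line of the circle. The index is $2d-b_+=1$, hence the derivative is onto.
\end{proof}

Let $(X,\omega,\iota)$ be as in \ref{main}. For an invariant compatible metric, $\iota$ reverses $J$. The map $\phi\mapsto\overline{\iota^*\phi}$ then makes the canonical $spin^c$-structure $\fs$ a real one.

\begin{lem}\label{two}
One has $b_+^{-\iota}=d$, $\ b_+^{\iota}=d-1$ and $\deg(X,\iota,\fs)=2$.
\end{lem}

\begin{proof}
The fixed set $F$ is Lagrangian, so its normal Euler number is $-\chi(F)$. Let $t_\pm$ be the traces of $\iota^*$ on the self-dual and anti-self-dual harmonic forms. The Lefschetz and $G$-signature formulas read $2+t_++t_-=\chi(F)$ and $t_+-t_-=-\chi(F)$. So $t_+=-1$, which gives the two dimensions.

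The degree may be computed with the invariant perturbation $\eta_r$. The involution reflects the circle of \ref{Taubes}. So the restriction of the monopole map to the fixed subspaces has two zeros, both regular. They are interchanged by the gauge transformation $-1$. This acts by $-1$ on the real spinors in the source and target of a finite dimensional approximation, and trivially on the forms. The dimensions of these two spinor spaces differ by $d$, which is even because $b_+\equiv3\bmod4$. Hence the two zeros have the same sign.
\end{proof}

Here is the obstruction.

\begin{prop}\label{obstruction}
Let $(X,\tau,\fs)$ satisfy $b_+^{-\tau}=d$ and $b_+^\tau=d-1$, and let $M\geq3$. Suppose there is a continuous family of symplectic forms $\omega_b$, $b\in S^M$, inducing the orientation of $X$, with canonical $spin^c$-structures isomorphic to $\fs$ and with
\[ \omega_{-b}=-\tau^*\omega_b. \]
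Then $\frac12\deg(X,\tau,\fs)$ is congruent to $0$ or $\pm1$ modulo $2^{\lfloor M/2\rfloor}$.
\end{prop}

\begin{proof}
Let $\R_-$ be the real sign representation. The linear part of $\mu_0$ has equivariant index
\[ d(\R+\R_-)-d\,\R-(d-1)\R_-=\R_-. \]
So $f_0=(\mu_0,0):\CA\to\CC\oplus\R_-$ has index zero in the representation ring. Its image lies in a hyperplane, hence $\deg f_0=0$. On the fixed subspaces its degree is $\pm\deg(X,\tau,\fs)$. By \ref{congruence}, it suffices to deform the constant family $f_0$ into a regular map with two zeros.

Polar decomposition with respect to $g_0$ provides metrics $g_b$ compatible with $\omega_b$, and $g_{-b}=\tau^*g_b$. By compactness of $S^M$, one value of $r$ exceeds the threshold of \ref{Taubes} for all $b$. The forms $\eta_b=\eta_r(\omega_b,g_b)$ satisfy $\eta_{-b}=-\tau^*\eta_b$. So the maps $\mu_b=\mu_{g_b,\eta_b}$ form a Fredholm map over $S^M$. It is homotopic to the constant family $\mu_0$: first scale the perturbations to zero, then move the metrics linearly to $g_0$.

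By \ref{Taubes} and the implicit function theorem, the zeros of the maps $\mu_b$ form a principal circle bundle $P\to S^M$. The involution acts on $P$ antilinearly. Thus $P/\Z_2$ is a circle bundle over $\RP^M$, whose fiber orientations form the non-trivial local system $\tilde\Z$. The only obstruction to a section lies in $H^2(\RP^M;\tilde\Z)$, and this group vanishes for $M\geq3$. So $P$ has an equivariant section $x_b=(\phi_b,\theta_b)$, and $\phi_b\neq0$.

Define $h_b:\CA\to\R_-$ by
\[ h_b(\phi,\theta)=\mathrm{Im}\,\langle\phi,\phi_b\rangle_{L^2(g_0)}. \]
This family is equivariant, since $\tilde\tau$ is antiunitary. The maps $(\mu_b,\lambda h_b)$ for $0\leq\lambda\leq1$ form a homotopy, as the first component alone bounds preimages. On the circle $P_b$, the function $h_b$ is a non-zero multiple of the sine of the angle from $x_b$. Therefore $(\mu_b,h_b)$ vanishes exactly at the two points $(\pm\phi_b,\theta_b)$, and its derivative there is invertible.
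\end{proof}

\begin{proof}[Proof of \ref{main}]
Let $\CS$ denote either $\CS_a$ or the space of all symplectic forms. Fix $m\geq1$, and apply \ref{tower} to the involution $\sigma$ of \ref{quoted}. This gives an involution $T_m$ and a map $g:S^m\to G$ satisfying \eqref{standard}.

Near a fixed point of $\iota$, choose an orientation preserving chart $\R^2\times\C\subset X$ in which $\iota$ equals $\rho$. Let $\tau$ be the involution of $X$ which is $T_m$ in the chart and $\iota$ outside. It acts on cohomology as $\iota$ does. The pair $(X,\tau)$ is an equivariant connected sum of $(X,\iota)$ with $2^m$ copies of $(S^4,\sigma)$. By \ref{quoted} and \ref{two}, the canonical $spin^c$-structure $\fs$ has a real structure covering $\tau$ with
\[ \deg(X,\tau,\fs)=2\cdot3^{2^m}. \]

Extend the diffeomorphisms $g(b)$ to $X$ by the identity, and put $\omega_b=g(b)_*\omega$. These forms lie in $\CS_a$. From $g(-b)=\tau\circ g(b)\circ\iota$ one gets
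\[ \omega_{-b}=-\tau^*\omega_b\qquad\text{for }b\in S^m. \]
Since $S^m$ is connected, the family lies in one path component $\CS'$ of $\CS$. Any of the diffeomorphisms $g(b)$ maps the component of $\omega$ homeomorphically onto $\CS'$. Each $\omega_b$ agrees with $\omega$ outside a ball, so all forms in $\CS'$ have canonical $spin^c$-structure $\fs$.

Now suppose that $\pi_k(\CS,\omega)=0$ for $m\leq k\leq2m+5$. For such $k$, a family $S^k\to\CS'$ extends over the upper hemisphere of $S^{k+1}$. If the family satisfies $\omega_{-b}=-\tau^*\omega_b$, this rule extends it over the lower hemisphere, again with values in $\CS'$. By induction we obtain a family as in \ref{obstruction} with $M=2m+6$. Hence $3^{2^m}$ is congruent to $0$ or $\pm1$ modulo $2^{m+3}$. But
\[ 3^{2^m}\equiv1+2^{m+2}\pmod{2^{m+3}}, \]
as one sees by repeated squaring, starting from $3^2=1+2^3$. This is a contradiction.
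\end{proof}

By Moser's theorem, the identity component $\Diff_0(X)$ fibers over the component of $\omega$ in $\CS_a$, with fiber $\Symp(X,\omega)\cap\Diff_0(X)$. The long exact homotopy sequence gives:

\begin{cor}
For $(X,\omega)$ as in \ref{main}, the map $\pi_k\Symp(X,\omega)\to\pi_k\Diff(X)$ fails to be an isomorphism for infinitely many $k$. \qed
\end{cor}

It remains to check the examples mentioned in the introduction.

\begin{cor}
The conclusion of \ref{main} holds
\begin{enumerate}
\item for the Fubini--Study form on every smooth complete intersection surface of odd geometric genus;
\item on the $K3$ surface, for some symplectic form in every real class $a$ of positive square which is orthogonal to an integral class of square $2$. Every integral class of positive square is of this kind.
\end{enumerate}
\end{cor}

\begin{proof}
A complete intersection is simply connected and has $b_+=2p_g+1$. Smooth complete intersections of a given multidegree are symplectomorphic, by Moser's theorem. Among them is one which is defined over $\R$ and passes through a real point. Complex conjugation provides the involution.

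For the second statement, let $v$ be integral with $v^2=2$ and $v\cdot a=0$. The real orthogonal complement of $v$ and $a$ has signature $(1,19)$. Choose in it a class $a'$ with $a'^2=a^2$, so generic that no integral class of square $-2$ is orthogonal to all of $v$, $a$ and $a'$. By surjectivity of the period map \cite[Ch.~VIII]{BHPV}, there is a marked $K3$ surface with holomorphic two-form $\Omega$ in the class $a+ia'$ and with K\"ahler class $v$. After changing the sign of $a'$ if necessary, the marking is induced by a diffeomorphism \cite{Matumoto}.

The isometry $x\mapsto(x\cdot v)v-x$ fixes $v$ and sends $[\Omega]$ to its negative. By the Torelli theorem it is induced by a holomorphic involution $\iota$, and $\iota^*\Omega=-\Omega$. The Lefschetz number of $\iota$ is $-18$, so there are fixed points. Thus \ref{main} applies to $\omega=\mathrm{Re}\,\Omega$.

Finally, an isometry of the $K3$ lattice moves any integral class into one hyperbolic summand. A second hyperbolic summand then contains the required class $v$.
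\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams, {\it Vector fields on spheres}, Ann. of Math. 75 (1962), 603--632.

\bibitem{Baraglia} D. Baraglia, {\it Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

\bibitem{BK} D. Baraglia and H. Konno, {\it On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, J. Topol. 15 (2022), 505--586.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, {\it Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BF} S. Bauer and M. Furuta, {\it A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. 155 (2004), 1--19.

\bibitem{tD} T. tom Dieck, {\it Transformation groups}, de Gruyter, 1987.

\bibitem{Donaldson} S.~K. Donaldson, {\it Moment maps and diffeomorphisms}, Asian J. Math. 3 (1999), 1--15.

\bibitem{Gromov} M. Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

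\bibitem{KPT} S. Kang, J. Park and M. Taniguchi, {\it Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem{Kronheimer} P.~B. Kronheimer, {\it Some non-trivial families of symplectic structures}, preprint, Harvard University.

\bibitem{Matumoto} T. Matumoto, {\it On diffeomorphisms of a K3 surface}, in: Algebraic and topological theories (Kinosaki, 1984), Kinokuniya, 1986, 616--621.

\bibitem{Miyazawa} J. Miyazawa, {\it A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem{Moser} J. Moser, {\it On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Salamon} D. Salamon, {\it Uniqueness of symplectic structures}, Acta Math. Vietnam. 38 (2013), 123--144.

\bibitem{Smirnov} G. Smirnov, {\it Symplectic mapping class groups of K3 surfaces and Seiberg--Witten invariants}, Geom. Funct. Anal. 32 (2022), 280--301.

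\bibitem{Taubes} C.~H. Taubes, {\it The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{Watanabe} T. Watanabe, {\it Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\bibitem{Torus} {\it Infinitely many nonisotopic symplectic forms on the four-torus}, arXiv:2612.10462.

\end{thebibliography}

\end{document}
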